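\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate,array}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title[Minimal and uniquely ergodic foliations]{Minimal and uniquely ergodic foliations of codimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R30; Secondary 37C85}

\begin{abstract}
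Let $\FF$ be a smooth foliation of dimension $p\geq3$ and codimension $q\geq2$ on a closed connected manifold. If $\FF$ preserves a transverse volume or symplectic form, we show that it can be exchanged for a foliation of the same kind which is minimal and uniquely ergodic, without changing the homotopy class of the plane field or the cohomology class of the form. Neither of the bounds on $p$ and $q$ can be lowered. When no transverse structure is required, the construction gives a foliation which is minimal together with all its small $C^1$ perturbations. In these dimensions, therefore, a manifold has a minimal foliation as soon as it has any foliation.
\end{abstract}

\maketitle

\section{Introduction}

A foliation is \emph{minimal} if each of its leaves is dense. Thurston's theorems \cite{Th74,Th76} tell which plane fields on a closed manifold are homotopic to foliations. The foliations that they produce contain generalized Reeb components, so these theorems leave open the question of which manifolds have minimal foliations. The question also has a conservative version. Everything in this paper is of class $C^\infty$ unless otherwise stated.

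\begin{defn}
A \emph{transverse form} for a foliation $\FF$ of codimension $q$ is a closed form $\omega$ with kernel $T\FF$ whose degree is either $q$ (a transverse volume) or $2$ (a transverse symplectic form). It determines a co-orientation and a transverse invariant measure. We say that $\FF$ is \emph{uniquely ergodic} if every transverse invariant measure is a multiple of this one.
\end{defn}

\begin{problem}
Let $\FF$ be a foliation of a closed connected manifold. Is $T\FF$ homotopic to the tangent field of a minimal foliation? If $\FF$ has a transverse form $\omega$, can the minimal foliation be chosen with a transverse form cohomologous to $\omega$, and uniquely ergodic?
\end{problem}

In codimension one the answers are known. The second is negative, because a closed $1$-form with integral periods has compact leaves. The first is negative on $S^3$ by Novikov's theorem \cite{Nov}. In higher dimensions it was settled by G.~Meigniez, who thereby answered a question of Lawson \cite{Law}.

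\begin{thm}\cite{Mei}
On a closed connected manifold of dimension at least $4$, every co-oriented foliation of codimension one is homotopic, as a plane field and as a Haefliger structure, to a minimal foliation.
\end{thm}

In higher codimension the familiar minimal foliations depend on special structure, such as a homogeneous space, a suspension or a torus action \cite{FH}. On a general manifold, P.~Schweitzer \cite{Sch} showed how to open the compact leaves with plugs. The strongest general statement that we know is due to G.~Kuperberg and K.~Kuperberg.

\begin{thm}\cite{KK}
A foliation of any codimension can be modified so that all its minimal sets have codimension one.
\end{thm}

This work makes the remaining step, to a minimal set of codimension zero, whenever the leaves have dimension at least three. It does so for both versions of the Problem.

\begin{thmA}\label{t:thm1}
Let $\FF$ be a foliation of dimension $p\geq3$ and codimension $q\geq2$ on a closed connected manifold $M$, with a transverse form $\omega$. There exists a minimal and uniquely ergodic foliation $\FF'$ of $M$, with a transverse form $\omega'$ cohomologous to $\omega$, such that $T\FF'$ and $T\FF$ are homotopic as co-oriented plane fields.
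\end{thmA}

\begin{thmA}\label{t:thm2}
Let $\FF$ be any foliation of dimension $p\geq3$ and codimension $q\geq2$ on a closed connected manifold $M$. Then $T\FF$ is homotopic to the tangent field of a foliation $\FF'$ which is \emph{stably minimal}: every foliation whose tangent field is sufficiently $C^1$ close to $T\FF'$ is minimal.
\end{thmA}

Theorem~\ref{t:thm1} applies to any fibre bundle over an oriented base, provided that the fibre and the base have dimensions at least $3$ and $2$. Simply connected fibres cannot be opened by a perturbation, by Reeb stability, so the change has to be a large one. The quaternionic Hopf fibrations give the following example.

\begin{cor}
For every $k\geq1$, the sphere $S^{4k+3}$ has a minimal and uniquely ergodic foliation of dimension $3$ with a transverse volume.
\end{cor}

By \cite{Th74}, a plane field of codimension at least two with trivial normal bundle is homotopic to a foliation. Hence Theorem~\ref{t:thm2} has this consequence.

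\begin{cor}
A closed connected $n$-manifold with $q$ pointwise independent vector fields, where $2\leq q\leq n-3$, has a stably minimal foliation of codimension $q$. In particular $S^{4k+3}$, $k\geq 1$, has stably minimal foliations of codimensions $2$ and $3$.
\end{cor}

Table~\ref{tb:table} shows whether the two questions of the Problem have an affirmative answer for all foliations of the given dimensions. The range of Theorem~\ref{t:thm1} is optimal (Proposition~\ref{p:sharp}). We do not know the optimal range of Theorem~\ref{t:thm2}.

\begin{table}[ht]
\begin{tabular}{|l|l|l|}
\hline
\textbf{Dimensions} & \textbf{First question} & \textbf{Second question}\\ \hline
$p=2$, $q=1$ & No \cite{Nov} & No\\ \hline
$p\geq3$, $q=1$ & Yes \cite{Mei} & No\\ \hline
$p\leq2$, $q\geq2$ & Not decided here & No\\ \hline
$p\geq3$, $q\geq2$ & Yes (Theorem~\ref{t:thm2}) & Yes (Theorem~\ref{t:thm1})\\ \hline
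\end{tabular}
\medskip
\caption{}
\label{tb:table}
\end{table}

One step of our construction resembles the transverse gluing of P.~Gusm\~ao and C.~Meni\~no Cot\'on \cite{GM}. They work along a transverse hypersurface whose trace foliation is a product with compact leaves. Any diffeomorphism of the transversal can then serve as the gluing map, and this map, which they assemble from diffeomorphisms of small support, decides which leaves are joined. They use this freedom to prescribe the topology of leaves in foliations that are already minimal. We use it to produce minimality.

A general foliation has no hypersurface along which regluing has any effect. One must first add handles to the leaves, and handles are born at singularities. In codimension one, Thurston \cite{Th76} and Meigniez \cite[Section 2.3]{Mei} showed that the singularities disappear if the handles are spread along a leafwise loop with suitable holonomy. Our foliated block is adapted from their model. We replace its pair of Morse points by a wrinkle in the sense of \cite{EM}, which allows the holonomy to preserve a volume or a symplectic form. In codimension one, the loop gets its holonomy by linking a further hole, and the process is ended with a closed transversal. In higher codimension closed transversals need not exist. The new point is that the process does not have to end: finitely many blocks can be threaded through one another so that each of them gets its holonomy from the gluing maps of the whole family. This circularity is in the spirit of the self-insertion of plugs \cite{KK}.

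The paper is organized as follows.
\begin{itemize}
\item In Section~\ref{s:blocks} we construct the foliated blocks.
\item In Section~\ref{s:gluings} we choose their gluing maps, and the corridors along which the blocks will run.
\item In Section~\ref{s:realizing} we thread the blocks and prove Theorems~\ref{t:thm1} and~\ref{t:thm2}.
\item In Section~\ref{s:final} we show that Theorem~\ref{t:thm1} is sharp and list what remains open.
\end{itemize}

\section{Construction of the foliated blocks}\label{s:blocks}

In Sections~\ref{s:blocks}--\ref{s:realizing} we assume $p\geq3$ and $q\geq2$. We write $D^k$ for the closed unit disk in $\R^k$, $S^1=\R/\Z$, and $X^t$ for the flow of a vector field $X$. In order to prove both theorems at once, let $\omega_0$ be the standard volume form of $\R^q$, its standard symplectic form, or zero.

\begin{defn}
Let $\Gamma$ be the pseudogroup of local diffeomorphisms of $\R^q$ that preserve $\omega_0$. A \emph{$\Gamma$-foliation} is a foliation defined by local submersions to $\R^q$ which differ by elements of $\Gamma$. The pullbacks of $\omega_0$ fit together into a closed form, called \emph{the form} of the $\Gamma$-foliation.
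\end{defn}

By the theorems of Moser and Darboux, a foliation with a transverse form is a $\Gamma$-foliation. For $\omega_0=0$ every foliation is one.

\begin{defn}
A \emph{gluing map} in an open set $V\subset\R^q$ is the endpoint $a=a_1$ of an isotopy $a_t$ which starts at the identity, preserves $\omega_0$ and is supported in a compact subset of $V$. A compactly supported vector field on $\R^q$ is \emph{admissible} if it preserves $\omega_0$ and, when $\omega_0$ is symplectic, its compactly supported Hamiltonian has integral zero.
\end{defn}

\begin{lemma}\label{l:cutoff}
Let $e$ be a constant vector field and let $N$ be an open neighborhood of a compact set $C\subset\R^q$. There is an admissible field supported in $N$ and equal to $e$ near $C$.
\end{lemma}

\begin{proof}
Let $\rho$ be compactly supported in $N$ and equal to $1$ near $C$. If $\omega_0=0$, take $\rho e$. Otherwise write $i_e\omega_0=d\beta$ and define $X$ by $i_X\omega_0=d(\rho\beta)$. In the symplectic case, first add to the function $\rho\beta$ a bump function supported in $N\setminus C$ that makes the integral zero.
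\end{proof}

Regard $D^{p-1}$ as a subset of $\R^{p-2}\times\R$, and call $A=D^{p-1}\cap(\{0\}\times\R)$ its \emph{axis}. The quotient of $D^{p-1}$ by $O(p-2)$ is a half disk whose straight side is $A$. Fix a closed disk $\Delta$ in the interior of the half disk. Its preimage in $D^{p-1}$ is $S^{p-3}\times\Delta$. We set
\[
W=D^{p-1}\setminus(S^{p-3}\times\Delta).
\]
This is a connected, relatively open set which contains $A$ and $\partial D^{p-1}$.

\begin{defn}
Let $B\subset\R^q$ be a closed round ball and let $X$ be an admissible field supported in $\intr B$. On $U=D^{p-1}\times S^1\times B$, with coordinates $(x,\phi,y)$, the \emph{standard foliation} $\cS$ is the $\Gamma$-foliation defined by the local submersions $X^{-\phi}(y)$. Its holonomy around $S^1$ is $X^1$. We call $\partial D^{p-1}\times S^1\times B$ the \emph{lateral boundary} of $U$.
\end{defn}

\begin{prop}[Foliated block]\label{p:block}
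For every closed round ball $B\subset\R^q$ there are a smaller concentric open ball $G$ and an admissible field $X$, supported in $\intr B\setminus\overline G$, with the following property. For any two gluing maps $a,b$ in $G$ there is a $\Gamma$-foliation $\BB$ of $U$ such that:
\begin{enumerate}[(a)]
\item $\BB=\cS$ near $\partial U$, as $\Gamma$-foliations;
\item every point of $U$ is joined to the lateral boundary by a leafwise path along which $\phi$ is constant;
\item over $W\times S^1$ the foliation $\BB$ is transverse to the factor $B$, and its holonomy over each arc $A\times\{\phi\}$ is the commutator $[a,b]=aba^{-1}b^{-1}$;
\item there is a homotopy of plane fields $\tau_t$ from $\tau_0=T\cS$ to $\tau_1=T\BB$ which is stationary near $\partial U$;
\item the forms of $\BB$ and $\cS$ differ by $d\beta$, with $\beta$ compactly supported in $\intr U$.
\end{enumerate}
\end{prop}

\begin{proof}
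We may assume that $B$ is centered at $0$. Write $y=(y',s)\in\R^{q-1}\times\R$ and $e=\partial_s$, and choose $\varepsilon>0$ such that $\{|y'|\leq\varepsilon,\ |s|\leq\varepsilon\}\subset\intr B$.

\smallskip
\emph{Adding handles.} Let $h_\lambda:\Delta\times[-\varepsilon,\varepsilon]\to[-\varepsilon,\varepsilon]$, $0\leq\lambda\leq1$, be a path of functions, all equal to $s$ near the boundary, which starts at $h_0=s$ and along which one cancelling pair of critical points of indices $1$ and $2$ is born in the standard way. After conjugating by a diffeomorphism of the interval, we may assume that $0$ lies strictly between the two critical values of $h_1$. A regular level of $h_\lambda$ is a disk or, between the critical values, a torus $H$ with one boundary circle. All the levels, including the singular ones, are path connected and meet $\partial\Delta\times[-\varepsilon,\varepsilon]$.

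Choose a function $\lambda(y')\in[0,1]$ equal to $1$ near $0$ and to $0$ for $|y'|\geq\varepsilon/2$. Define $F:D^{p-1}\times B\to B$ by $F(x,y)=(y',f(x,y))$, where
\[
f(x,y)=h_{\lambda(y')}(w,s)\quad\text{if } x=(\sigma,w)\in S^{p-3}\times\Delta,\ |y'|\leq\varepsilon,\ |s|\leq\varepsilon,
\]
and $f(x,y)=s$ elsewhere. Then $F(x,y)=y$ for $x\in W$ and near the boundary, and every fibre of $F$ is path connected and meets $\partial D^{p-1}\times B$. The critical values of $F$ form a compact set $C\subset\intr B\setminus\{0\}$. At a critical point, the image of $dF$ is the kernel of
\[
\ell=ds-\sum_{i<q}\frac{\partial f}{\partial y_i}\,dy_i ,
\]
and $\ell(e)=1$.

Let $G$ be an open ball centered at $0$ whose closure is contained in $\intr B\setminus C$. By Lemma~\ref{l:cutoff} there is an admissible field $X$ supported in $\intr B\setminus\overline G$ and equal to $e$ near $C$. The form $dF-(X\circ F)\,d\phi$ has rank $q$ everywhere, so the maps $X^{-\phi}(F(x,y))$ are submersions. They define a $\Gamma$-foliation $\BB_0$ of $U$.

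\smallskip
\emph{Regluing.} By Ehresmann's theorem $F^{-1}(G)\cong\Lambda\times G$, where
\[
\Lambda=W\cup(S^{p-3}\times H),
\]
and the identification can be taken to be the identity over $W$. As $X$ vanishes on $G$, the leaves of $\BB_0$ in $F^{-1}(G)\times S^1$ are the manifolds $\Lambda\times S^1\times\{y\}$.

The manifold $\Lambda$ is obtained by rotating the half disk in which $\Delta$ has been replaced by $H$. Take two disjoint properly embedded arcs which cut $H$ into a disk. Their four endpoints alternate along $\partial H$. Prolong the arcs, disjointly and outside $H$, until they reach the axis orthogonally. Rotating them gives two disjoint, two-sided spheres $\Sigma_a,\Sigma_b$ of dimension $p-2$ in $\intr\Lambda$. The axis crosses them alternately, and it crosses each of them twice with opposite signs.

Now cut along the transverse hypersurfaces $\Sigma_a\times S^1\times G$ and $\Sigma_b\times S^1\times G$, and reglue by $\id\times a$ and $\id\times b$. Explicitly, let $\Sigma_a\times[0,1]$ be a thin collar and let $a_t$ be an isotopy as in the definition of a gluing map, constant for $t$ near $0$ and $1$. Over the collar, replace the submersion $y\in G$ by $a_t^{-1}(y)$, where $t$ is the collar coordinate. Do the same for $b$. This defines a $\Gamma$-foliation $\BB$, equal to $\BB_0$ outside a compact subset of $\intr\Lambda\times S^1\times G$. We name and co-orient the spheres so that the holonomy along $A$ is $[a,b]$.

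Properties (a) and (c) are now clear. In $F^{-1}(G)\times S^1$, property (b) is obtained by lifting a path of the connected manifold $\Lambda$ that ends on $\partial\Lambda$. Elsewhere it holds because $F^{-1}(y)\times\{\phi\}$ is path connected and lies in a leaf. Property (e) follows from (a), since $H^k_c(\intr U;\R)\cong H_{p+q-k}(S^1;\R)=0$ for $k\leq q$.

\smallskip
\emph{The homotopy.} Shortening the isotopies $a_t,b_t$ deforms $T\BB$ to $T\BB_0$. Next, let $F_r=(1-r)F+ry$ for $0\leq r\leq1$. Let $\rho\geq0$ be compactly supported in the interior of $D^{p-1}\times B$ and equal to $1$ on the support of $F-y$. For $t\geq0$ consider
\[
\theta_{r,t}=dF_r-(X\circ F_r+t\rho\,e)\,d\phi .
\]
This form has rank $q$ at the regular points of $F_r$. At a critical point of $F_r$ it has rank $q$ if and only if $\ell_r(X\circ F_r)+t\neq0$, where $\ell_r$ is defined from $F_r$ as $\ell$ was from $F$. For $r=0$ this quantity is $1+t$. By compactness, there is $t_0$ for which it is positive for all $r$. For $r=1$ there are no critical points. So the kernels of $\theta_{r,t}$, along the path
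\[
(r,t):\quad(0,0)\to(0,t_0)\to(1,t_0)\to(1,0),
\]
join $T\BB_0$ to $T\cS$. This proves (d).
\end{proof}

\section{Transverse gluings}\label{s:gluings}

Let $\FF$ be a $\Gamma$-foliation of dimension $p$ on a closed connected manifold $M$. We begin by fixing a complete transversal.

\begin{lemma}\label{l:transversal}
There are finitely many closed round balls $T_l\subset\R^q$, with disjoint union $T$, and an embedding $\R^p\times T\hookrightarrow M$ on which $\FF$ is the $\Gamma$-foliation defined by the projection to $T$, with the following property. If $4r_l$ is the radius of $T_l$ and $O_l$ is the concentric open ball of radius $r_l$, then every leaf meets $\{0\}\times O$, where $O=\bigsqcup_l O_l$.
\end{lemma}

\begin{proof}
Take finitely many foliated charts $\R^p\times V_i$ and compact sets $C_i\subset V_i$ such that every leaf meets some $\R^p\times C_i$. We treat the charts in turn. The transverse balls already chosen meet each plaque in a discrete set. So for every $y\in C_i$ there are a point $x_y\in\R^p$ and a closed ball $T_y\subset V_i$ centered at $y$ such that $\{x_y\}\times T_y$ misses them. Keep finitely many $y$ for which the open balls of one quarter of the radius cover $C_i$, and perturb the $x_y$ so that they are distinct. At the end, thicken all the transverse balls by small disjoint leafwise balls.
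\end{proof}

Let $\Omega_l\subset T_l$ be the concentric open ball of radius $3r_l$, and $\Omega=\bigsqcup_l\Omega_l$. We shall repeatedly use the fact that a leaf meets $D^p\times T$ in a locally finite family of disjoint disks, so that it stays connected when they are removed.

\begin{defn}
A \emph{corridor} over a closed cube $Q\subset\intr T$ is an embedding $c:[0,1]\times D^{p-1}\times Q\to M$ with the following properties.
\begin{itemize}
\item Each $[0,1]\times D^{p-1}\times\{y\}$ is mapped into a leaf.
\item The image meets $D^p\times T$ only for $t=0$ and $t=1$.
\item In the chart $\R^p\times T$ we have $c(t,x,y)=(u(t,x),y)$ for $t$ near $0$ and $c(t,x,y)=(v(t,x),\gamma(y))$ for $t$ near $1$, with $\gamma(Q)\subset O$. The \emph{gates} $u(0,D^{p-1})$ and $v(1,D^{p-1})$ are disjoint disks in $\partial D^p$, which the corridor reaches transversely.
\end{itemize}
The map $\gamma\in\Gamma$ is the \emph{holonomy} of the corridor. A \emph{lane} of $c$ is its restriction to a smaller disk in $D^{p-1}$.
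\end{defn}

When $q\geq p-1$, general position does not separate two $q$-parameter families of leafwise arcs. We separate them by cutting the parameter space into small pieces.

\begin{lemma}\label{l:corridors}
There are finitely many pairwise disjoint corridors such that the interiors of their cubes cover $\overline\Omega$.
\end{lemma}

\begin{proof}
Given $y\in\overline\Omega$, join $\partial D^p\times\{y\}$ to $\partial D^p\times O$ by an embedded leafwise arc whose interior misses $D^p\times T$. Thicken it to a strip in its leaf and lift the strip to the nearby leaves. This gives a corridor over a small cube around $y$. Hence there are corridors $c_1,\dots,c_m$, not necessarily disjoint, over cubes $Q_i$ whose interiors cover $\overline\Omega$. Extend each $c_i$ to a leaf preserving embedding of a neighborhood of its domain.

For $\varepsilon>0$, consider the closed coordinate cubes $R$ of side $2\varepsilon$, with vertices in $\varepsilon\Z^q$, that meet $\overline\Omega$. Their interiors cover $\overline\Omega$, and for small $\varepsilon$ each of them lies in some $Q_{i(R)}$. We choose, one after another, points $x_R\in\intr D^{p-1}$ such that the sets
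\[
L_R=c_{i(R)}([0,1]\times\{x_R\}\times R)
\]
are pairwise disjoint. Below, $\kappa$ denotes various constants independent of $\varepsilon$.

For each pair $i,i'$, the compact set $c_{i'}^{-1}(\operatorname{im}c_i)$ is covered by finitely many rectangular boxes on which
\[
c_i^{-1}c_{i'}(t,x,y)=(\Phi(t,x,y),h(y)),
\]
with $\Phi$ Lipschitz and $h$ bi-Lipschitz. Fix $R$ and put $i=i(R)$. A set $L_{R'}$ that has already been chosen can meet $c_i([0,1]\times D^{p-1}\times R)$ only if one of these finitely many maps $h$ sends a point of $R'$ into $R$. This happens for at most $\kappa$ cubes $R'$. For each of them, the projection of $c_i^{-1}(L_{R'}\cap\operatorname{im}c_i)$ to $D^{p-1}$ lies within distance $\kappa\varepsilon$ of at most $\kappa$ curves of length at most $\kappa$. So the forbidden values of $x_R$ form a set of volume at most $\kappa\varepsilon^{p-2}$. Since $p\geq3$, the choice is possible when $\varepsilon$ is small.

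Finally, thicken each $L_R$ using a sufficiently small disk around $x_R$.
\end{proof}

We fix such a family of corridors. The gluing maps will come from the fragmentation and perfectness theorems for the classical groups of diffeomorphisms. They are due to Thurston for $\omega_0=0$ and for volume forms with $q\geq3$, and to Banyaga for symplectic forms. Admissibility ensures that the Calabi invariant vanishes, and there is no flux on a ball.

\begin{prop}\cite{ThBull,Ban78,Ban97}\label{p:fragmentation}
Let an open ball in $\R^q$ be covered by open sets $V_k$. The time-one map of an admissible field supported in the ball is a finite product of commutators $[a,b]$, where in each factor $a$ and $b$ are gluing maps in one and the same $V_k$.
\end{prop}

In the next lemma the maps $\psi_j$ and $X_j^1$ are extended by the identity to diffeomorphisms of $T$. The important point is that the group $\Pi$ contains the holonomies which the blocks themselves require.

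\begin{lemma}\label{l:gluing}
Let $g_1,\dots,g_m$ be time-one maps of admissible fields, each supported in some $\Omega_l$. There is a finite set of indices $j$, and for each of them
\begin{itemize}
\item a corridor $c_j$ of our family (repetitions are allowed), with cube $Q_j$ and holonomy $\gamma_j$,
\item a closed round ball $B_j\subset\gamma_j(\intr Q_j)$, with $G_j$ and $X_j$ as in Proposition~\ref{p:block},
\item gluing maps $a_j,b_j$ in $G_j$,
\end{itemize}
such that the group $\Pi$ generated by the maps $\psi_j=\gamma_j^{-1}[a_j,b_j]\gamma_j$ contains every $g_i$ and every $X_j^1$.
\end{lemma}

\begin{proof}
For $y\in\overline\Omega$, choose a corridor with $y\in\intr Q$ and a closed ball $B\subset\gamma(\intr Q)$ centered at $\gamma(y)$. Let $G$ and $X$ be given by Proposition~\ref{p:block}. The open set $\gamma^{-1}(G)$ contains $y$, so finitely many of these sets, say $V_k=\gamma_k^{-1}(G_k)$, cover $\overline\Omega$.

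The corresponding fields $X_k$ are admissible and supported in $O\subset\Omega$. Apply Proposition~\ref{p:fragmentation}, with the cover $\{V_k\}$, to each of the finitely many maps $g_i$ and $X_k^1$. Let $j$ index all the commutators that appear. If the $j$-th commutator is formed in $V_k$, assign to $j$ the corridor, the balls and the field of index $k$.
\end{proof}

\section{Realizing the minimal foliations}\label{s:realizing}

We keep the notation of Section~\ref{s:gluings}. Both theorems will follow from the next proposition, which inserts arbitrary holonomy without trapping any leaf.

\begin{prop}\label{p:threading}
Let $g_1,\dots,g_m$ be as in Lemma~\ref{l:gluing}. There are a $\Gamma$-foliation $\FF'$ of $M$ and a point $x_*\in\intr D^p$ such that:
\begin{enumerate}[(a)]
\item $\FF'=\FF$ near $\{x_*\}\times T$, as $\Gamma$-foliations, and each $g_i$ is the holonomy of $\FF'$ along a continuous family of leafwise paths from this transversal to itself;
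\item every leaf of $\FF'$ meets $\{x_*\}\times O$;
\item $T\FF'$ is homotopic to $T\FF$ by a homotopy which is stationary near $\{x_*\}\times T$, and the forms of $\FF'$ and $\FF$ are cohomologous.
\end{enumerate}
\end{prop}

\begin{proof}
Take the data of Lemma~\ref{l:gluing}. Let $U_j,\cS_j,\BB_j,\tau_{j,t},\beta_j$ be the corresponding objects of Proposition~\ref{p:block}. We first install one half of every block. We then close up all the blocks, passing through the halves already installed.

\smallskip
\emph{Step 1: the first halves.} Choose embeddings $e_j:D^{p-1}\times[0,\frac12]\to\intr D^p$ with disjoint images, which we call the \emph{strips}. Put
\begin{equation}\label{e:first}
\iota_j(x,\phi,y)=\bigl(e_j(x,\phi),\ \gamma_j^{-1}X_j^{-\phi}(y)\bigr)\in D^p\times T,\qquad 0\leq\phi\leq\tfrac12 .
\end{equation}
This embeds one half of $U_j$ in $M$ and pulls $\FF$ back to $\cS_j$. Let $J=[\frac18,\frac38]$, and let $\chi:S^1\to[0,1]$ be supported in $(0,\frac12)$ and equal to $1$ near $J$. Define a plane field $\xi$ on $M$ as the image of $\tau_{j,\chi(\phi)}$ on the image of~\eqref{e:first}, and as $T\FF$ elsewhere. It is homotopic to $T\FF$ through the fields $\tau_{j,t\chi(\phi)}$.

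Call $e_j(W\times\intr J)$ the $j$-th \emph{window}. Let $P\subset D^p$ be the union of the windows and the complement of the strips. It is connected and relatively open. On the open set
\[
E=\bigl(M\setminus(D^p\times T)\bigr)\cup(P\times T)
\]
the field $\xi$ is tangent to a $\Gamma$-foliation $\HH$.

By Proposition~\ref{p:block}(c), $\HH$ makes $P\times T$ into a flat bundle over $P$ with fibre $T$. This bundle is horizontal away from the windows. Its holonomy across the $j$-th window, along $e_j(A\times\{\frac14\})$, is $\psi_j$, because the flow of $X_j$ commutes with $a_j$ and $b_j$. The complement of the strips is connected. Therefore \emph{any two points of this complement are joined by a path in $P$ whose holonomy is any prescribed element of $\Pi$.}

\smallskip
\emph{Step 2: closing up the blocks.} Fix $x_*\in\intr D^p$ outside the strips, and loops in $P$ based at $x_*$ with holonomies $g_1,\dots,g_m$. For every $j$ choose two thin lanes of $c_j$, in such a way that all the lanes are pairwise disjoint and so are all their gates in $\partial D^p$. Now consider the following route:
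\begin{enumerate}[(i)]
\item an arc in $P$ with trivial holonomy, from the face $e_j(D^{p-1}\times\{\frac12\})$ to the initial gate of the first lane;
\item the first lane;
\item an arc in $P$ with holonomy $X_j^1\in\Pi$, from the final gate of the first lane to the final gate of the second;
\item the second lane, run backwards;
\item an arc in $P$ with trivial holonomy, from the initial gate of the second lane to the face $e_j(D^{p-1}\times\{0\})$.
\end{enumerate}
Its total holonomy is $\gamma_j^{-1}X_j^1\gamma_j$. Since $p\geq3$, the arcs of all the routes can be taken to be embedded, pairwise disjoint, disjoint from the loops at $x_*$, and in $\intr D^p$ except for their ends at the gates.

Thicken the arcs to disjoint $1$-handles which still miss those loops and which continue smoothly the lanes and the maps $e_j$. The two lanes of a route lie in the same corridor and are run in opposite directions, so the route preserves the orientation of the leaves. Hence the cross sections can be parametrized by $D^{p-1}$ so as to match $e_j$ at both ends. Lifting the handles to the leaves of $\HH$ and adding the lanes, we obtain pairwise disjoint embeddings
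\[
\Theta_j:D^{p-1}\times[\tfrac12,1]\times\gamma_j^{-1}(B_j)\to M .
\]
They take values in $E$ for $\frac12<\phi<1$, they pull $\HH$ back to the $\Gamma$-foliation defined by the last coordinate, and
\[
\Theta_j(x,\tfrac12,z)=(e_j(x,\tfrac12),z),\qquad
\Theta_j(x,1,z)=\bigl(e_j(x,0),\ \gamma_j^{-1}X_j^1\gamma_j(z)\bigr).
\]
Put
\begin{equation}\label{e:second}
\iota_j(x,\phi,y)=\Theta_j\bigl(x,\phi,\gamma_j^{-1}X_j^{-\phi}(y)\bigr),\qquad\tfrac12\leq\phi\leq1 .
\end{equation}
At $\phi=1$ the factors $X_j^1$ and $X_j^{-1}$ cancel. So \eqref{e:first} and \eqref{e:second} define a smooth map $\iota_j:U_j\to M$, and on the second half $\iota_j^*\HH=\cS_j$.

\smallskip
\emph{Step 3: the foliation $\FF'$.} The blocks pass through one another, and possibly through themselves, but only in the windows. Thus $\iota_j$ is an embedding on $\{\phi\notin\intr J\}$, and the compact sets
\[
N_j=\iota_j(\{\phi\notin\intr J\})
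\]
are pairwise disjoint. On $N_j$ the field $\xi$ corresponds to $\tau_{j,\chi(\phi)}$, where $\chi=0$ on the second half. This field agrees with $T\BB_j$ near $\partial N_j$. Outside the $N_j$, the field $\xi$ is tangent to $\FF$ or to the middle part of some $\BB_j$. We can therefore define a $\Gamma$-foliation $\FF'$ as the image of $\BB_j$ on each $N_j$, and by $\xi$ elsewhere.

The lifts of the loops at $x_*$ miss the $N_j$, which gives (a). The fields $\tau_{j,t+(1-t)\chi(\phi)}$ on the $N_j$ join $\xi$ to $T\FF'$. If $\omega$ is the form of $\FF$, then the form
\[
\omega_1=\omega+\sum_j d\,\iota_{j*}(\chi\beta_j)
\]
restricts on $E$ to the form of $\HH$, and the form of $\FF'$ is
\[
\omega'=\omega_1+\sum_j d\,\iota_{j*}\bigl((1-\chi)\beta_j\bigr).
\]
Each push-forward makes sense because $\iota_j$ is an embedding on the support of the form concerned. This proves (c).

\smallskip
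\emph{Step 4: the leaves.} Let $N=\bigcup_jN_j$. The set $E\cap N$ is the union of the \emph{tubes} $\iota_j(\{\frac12<\phi<1\})$. Since $\{x_*\}\times O\subset E\setminus N$, assertion (b) follows from the next three facts.

\emph{Every leaf of $\HH$ meets $\{x_*\}\times O$.} Any point of $P\times T$ is joined in its leaf to $\partial D^p\times T$. Outside $\intr D^p\times T$ we have $\HH=\FF$, and what is left there of a leaf of $\FF$ is connected and meets $\partial D^p\times O$. From that set one reaches $\{x_*\}\times O$ over a path that avoids the strips.

\emph{Two points of $E\setminus N$ on the same leaf of $\HH$ are on the same leaf of $\FF'$.} Join them by a path in a leaf of $\HH$. It meets finitely many plaques $D^{p-1}\times(\frac12,1)$ of the tubes. The end faces of the tubes are not in $E$, so the path enters and leaves such a plaque through $\partial D^{p-1}\times(\frac12,1)$. This set is connected because $p\geq3$, and $\FF'=\HH$ near it. Divert the path along it, between the first entrance and the last exit. After doing so for each plaque, we have a path in a leaf of $\FF'$.

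\emph{Every leaf of $\FF'$ meets $E\setminus N$.} By Proposition~\ref{p:block}(b), a point of $N_j$ is joined within $N_j$ to the lateral boundary. Going slightly further along the leaf, one arrives in $E\setminus N$. A point outside $E\cup N$ lies over a strip, either in the middle part $\phi\in J$ of a block or at a height where $\xi$ is horizontal. In both cases there is a path tangent to $\xi$ that leaves the strip laterally and ends in $E$. It lies in a leaf of $\FF'$ until it first meets $N$. So the leaf meets either $E\setminus N$ or $N$, and the second case has already been treated.
\end{proof}

From now on we identify $T$ with $\{x_*\}\times T$. We shall use the following observation. Suppose that every leaf of a foliation meets $O$, and that for each $l$ every leaf which meets $O_l$ is dense in $O_l$. The saturations $M_l$ of the $O_l$ form an open cover of $M$, and the closure of a leaf contains each $M_l$ that it meets. That closure is therefore open. As $M$ is connected, the foliation is minimal.

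\begin{proof}[\textbf{Proof of Theorem~\ref{t:thm1}}]
For each $l$, choose vectors $v_0,\dots,v_q$ which generate a dense subgroup of $\R^q$ and satisfy $\sum|v_i|<r_l$. By Lemma~\ref{l:cutoff} there are admissible fields, supported in $\Omega_l$, which are equal to $v_0,\dots,v_q$ on the concentric closed ball of radius $2r_l$. Apply Proposition~\ref{p:threading} to the time-one maps of all these fields. The homotopy in (c) is stationary on a nonempty open set, so it respects the co-orientations. It remains to study the dynamics of $\FF'$.

Let $v=\sum n_iv_i$ with $n_i\in\Z$, and suppose that $y$ and $y+v$ lie in $O_l$. We can go from $y$ to $y+v$ by steps $\pm v_i$ in such a way that each intermediate point has the form $y+\sum m_iv_i$, with $|m_i-tn_i|\leq1$ for all $i$ and some $t\in[0,1]$. These points are at distance less than $r_l$ from the segment $[y,y+v]$, so they lie in the interior of the ball of radius $2r_l$. Hence the translation by $v$ is a holonomy map of $\FF'$ near $y$. It follows that every leaf meeting $O_l$ is dense in $O_l$, and so $\FF'$ is minimal.

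Let $\mu$ be a transverse invariant measure. Its restriction to $O_l$ is locally invariant under a dense group of translations, hence under all translations. So it is a multiple of Lebesgue measure. On $M_l$, therefore, $\mu$ is a constant multiple of the measure defined by $\omega'$. The constants agree wherever two of the $M_l$ overlap, and $M$ is connected. Thus $\FF'$ is uniquely ergodic.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t:thm2}}]
Take $\omega_0=0$. We insert a system of contractions, a standard source of stable minimality (see \cite{GHS}). Fix $l$, put the center of $T_l$ at the origin, and let $K_l$ be the closed ball of radius $2r_l$. Choose finitely many points $o_i$, with $|o_i|\leq\frac32r_l$, such that the maps $g_i(y)=\frac12(y+o_i)$ satisfy
\begin{equation}\label{e:contractions}
g_i(K_l)\subset\intr K_l,\qquad \overline{O_l}\subset\bigcup_i g_i(O_l).
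\end{equation}
On $K_l$, the map $g_i$ is the time-one map of the field $(\log2)(o_i-y)$, which we cut off in $\Omega_l\setminus K_l$. Apply Proposition~\ref{p:threading} to all these maps, for all $l$.

Let $\FF''$ be a foliation whose tangent field is $C^1$ close to $T\FF'$. By compactness of $M$, every leaf of $\FF''$ still meets $O$. By Proposition~\ref{p:threading}(a), $\FF''$ has holonomy maps $g_i''$ on $K_l$ which are $C^1$ close to the $g_i$. We may assume that they are $\frac23$-Lipschitz and satisfy \eqref{e:contractions}. Let $y,z\in O_l$. For every $k$, \eqref{e:contractions} gives a composition $g$ of $k$ of these maps with $z\in g(O_l)$, and then
\[
|g(y)-z|\leq2r_l\,(2/3)^k .
\]
So the leaf of $\FF''$ through $y$ is dense in $O_l$, and $\FF''$ is minimal.
\end{proof}

\section{Final Comments}\label{s:final}

Theorem~\ref{t:thm1} fails as soon as one of its two bounds is lowered.

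\begin{prop}\label{p:sharp}
The conclusion of Theorem~\ref{t:thm1} is false for the following product foliations, with the transverse form pulled back from the second factor:
\begin{enumerate}[(a)]
\item $L\times S^1$, for any closed connected $L$ $(q=1)$;
\item $S^2\times N$, for any closed connected $N$ with a volume or symplectic form $(p=2)$;
\item $S^1\times S^2$ $(p=1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\FF'$ and $\omega'$ exist. In case (a) the periods of $\omega'$ form a discrete group, so all the leaves are compact.

In case (b), the Euler class of $T\FF'$ is that of the first factor, and the foliation cycle defined by $\omega'$ is homologous to a positive multiple of $S^2\times\{\ast\}$. So the average Euler characteristic of the leaves is positive. By a theorem of Connes \cite{Con} (see also \cite{Can}), some leaf is then a sphere.

In case (c), $\FF'$ is a uniquely ergodic flow whose asymptotic cycle is nonzero. By Schwartzman's theorem \cite{Schw} it has a global cross section, which must be a union of spheres. The return map has a periodic point, so there is a closed leaf.
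\end{proof}

The foliation $\FF'$ differs from $\FF$ only in $D^p\times T$ and in the corridors. Both can be made as thin as desired in the direction of the leaves. In both theorems we can therefore require $\FF'=\FF$ outside a set of arbitrarily small volume.

We have not decided whether Theorem~\ref{t:thm2} holds for $p=1$ or $p=2$. The existence of a minimal flow on $S^3$ is Gottschalk's problem, about which our method says nothing. For $p=2$ the block of Proposition~\ref{p:block} does not exist, and the routes of Section~\ref{s:realizing} would cross one another. Proposition~\ref{p:sharp}(b) shows that a solution for $p=2$ cannot come from a construction which also works in the conservative setting.

Finally, Theorem~\ref{t:thm1} starts from a foliation that already has a transverse form. It reduces the existence of minimal and uniquely ergodic foliations in a given cohomology class to the existence of some foliation in that class. We do not address the latter question, which asks for a conservative counterpart of Thurston's theorem.

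\end{document}
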